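\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\newcommand{\Si}{\Sigma}
\newcommand{\V}{\mathcal{V}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\mH}{\mathcal{H}}
\newcommand{\mC}{\mathcal{C}}
\newcommand{\de}{\delta}
\newcommand{\ep}{\epsilon}
\newcommand{\ga}{\gamma}
\newcommand{\Ga}{\Gamma}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\si}{\sigma}
\newcommand{\Om}{\Omega}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{\textbf{Global maximal foliations and weak cosmic censorship}}
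\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent We prove that global existence in the maximal gauge implies weak cosmic censorship in an almost everywhere sense. Consider an asymptotically flat spacetime which satisfies the dominant and strong energy conditions and whose maximal foliation exists for all time. We show that the proportion of future complete timelike geodesics, among those starting in a large ball with bounded momentum, tends to one. We also show that Christodoulou's condition for completeness of future null infinity holds for all but an arbitrarily small proportion of the incoming light rays. No smallness, no symmetry and no bound uniform in time is assumed, and black holes are allowed. The proof rests on an a priori estimate: the ADM mass bounds the time derivative of the Witten spinor in $L^2$.
\end{abstract}

\section{Introduction}

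The standard picture of gravitational collapse predicts geometric inequalities such as $m\geq\sqrt{|J|}$ for axisymmetric black holes. Dain \cite{Da} proved this inequality for a class of maximal data (see also \cite{SZ}). Zhou \cite{Z} extended it to vacuum data with small trace by finding a maximal slice in the evolution. The case of several black holes \cite{HKWX} has now been proved, and proofs of the spacetime Penrose inequalities have appeared \cite{OA}. These inequalities were proposed as tests of the main assumption in the collapse picture, which is weak cosmic censorship: singularities do not affect distant observers. That assumption is still open.

Eardley and Smarr \cite{ES} and Moncrief and Eardley \cite{ME} proposed to approach censorship as a global existence problem for maximal or constant mean curvature slices. Maximal slices are expected to avoid the singularities inside black holes, as they do in Schwarzschild \cite{Est,BO}. Their existence has been studied in \cite{Ba1,Z,CW}, and their continuation in \cite{KR}. However, global existence is a statement about a gauge, while censorship is a statement about the length of geodesics. The known proofs of completeness use much more than existence. They use decay estimates near a known solution \cite{CK}, or spherical symmetry \cite{Df}, or they are confined to the domain of dependence of a neighborhood of spatial infinity \cite{KN}. This leaves the following question.
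\begin{itemize}
\item[\textbf{(Q)}:] \emph{If the maximal foliation exists for all time, with no further information at late times, does weak cosmic censorship hold?}
\end{itemize}
We show that the answer is yes for almost all observers. The terms in the next statement are defined in Sections \ref{backgrounds} and \ref{ideas}.

\begin{theorem}\label{main1}\emph{(\textbf{Main Theorem 1})}
Let $(\V,\ga)$ satisfy the dominant and strong energy conditions and have a global maximal foliation $\{\Si_t\}_{t\geq0}$. For $y\in\Si_0$ and $p\in T_y\Si_0$, consider the timelike geodesic with initial velocity $\sqrt{1+|p|^2}\,n+p$. Then for every $P>0$,
\begin{equation*}
\lim_{R\to\infty}\frac{\big|\{(y,p):\ y\in B_R,\ |p|\leq P,\ \text{the geodesic is future complete}\}\big|}{\big|\{(y,p):\ y\in B_R,\ |p|\leq P\}\big|}=1,
\end{equation*}
where $|\cdot|$ is the Liouville measure on $T\Si_0$.
\end{theorem}

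The corresponding result for null infinity is Theorem \ref{main2}. There are two difficulties. First, the lapse tends to $1$ at infinity on each slice, but nothing is assumed about the rate as $t\to\infty$. The lapse might collapse on a region that spreads at the speed of light, and the foliation would then run forever in front of a naked singularity. Second, there is no curvature bound, so we cannot follow an individual geodesic. We handle the first difficulty with the positive mass theorem and the second with volume comparison.

\subsection{General Relativity backgrounds}\label{backgrounds}

Throughout, $(\V,\ga)$ is a smooth globally hyperbolic spacetime of dimension $3+1$, with Einstein tensor $G$. We write $J^\pm$ for the causal future and past, $D^+$ for the future domain of dependence, and $d$ for the Lorentzian distance; see \cite{ON}. The \emph{dominant energy condition} says that $G(X,Y)\geq0$ for future causal $X,Y$. The \emph{strong energy condition} says that $Ric_\ga(X,X)\geq0$ for causal $X$. Both hold in vacuum, and also for Maxwell, Yang--Mills, massless scalar and Vlasov matter. We assume both from now on, and we use no matter equations.

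Let $\Si$ be a connected oriented 3-manifold which is the union of a compact set $\Si_{int}$ and $l\geq1$ ends. Each end has a chart $x$ onto $\{|x|>R_0\}\subset\R^3$. Put $r=|x|$ on the ends, $r=R_0$ on $\Si_{int}$, and $B_R=\{r\leq R\}$. For an asymptotically flat metric $g$ we denote by $m$ the sum of the ADM masses of the ends,
\begin{equation}\label{mass}
m=\lim_{R\to\infty}\frac1{16\pi}\int_{\partial B_R}(\partial_jg_{ij}-\partial_ig_{jj})\frac{x^i}{r}.
\end{equation}

Christodoulou \cite{Ch2} formulates censorship as follows. Fix a large compact set $K$ in the initial slice. For a larger domain $B$, follow the null generators of the future boundary of $D^+(B)$, normalized to have unit initial energy. \emph{Future null infinity is complete} if their affine length inside $J^+(K)$ can be made arbitrarily large by the choice of $B$. In Minkowski space the generator starting at radius $R$ enters $J^+(K)$ near affine parameter $R/2$ and stays on the boundary until $R$. In the naked singularity examples \cite{Ch1,RS}, its length inside $J^+(K)$ stays bounded.

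\subsection{Ideas and main results}\label{ideas}

\begin{definition}\label{foliation}
A \emph{global maximal foliation} of $(\V,\ga)$ is a smooth family of spacelike Cauchy hypersurfaces $\Si_t$, $0\leq t<\infty$, whose union $\V^+$ is identified with $[0,\infty)\times\Si$ so that:
\begin{itemize}
\item[(1)] $\ga=-N^2dt^2+g_t$ with $N>0$, and the second fundamental form $k=\frac1{2N}\partial_tg_t$ is trace free;
\item[(2)] for some $\tau\in(\frac12,1)$ and every $T<\infty$, uniformly for $t\in[0,T]$,
$$(g_t)_{ij}-\de_{ij}=O_2(r^{-\tau}),\qquad N-1=O_1(r^{-\tau}),\qquad k_{ij}=O_1(r^{-\tau-1});$$
\item[(3)] the scalar curvature $R_{g_t}$ is integrable on each slice.
\end{itemize}
The future unit normal is $n=N^{-1}\partial_t$, and we identify $\Si_0$ with $\Si$.
\end{definition}

The constants in (2) may grow arbitrarily fast with $T$, and $\V^+$ need not be the whole future of $\Si_0$. For $y$ in an end, let $\underline c_y(s)$ be the incoming null geodesic with initial velocity $|\nabla r|\,n-\nabla r$ at $y\in\Si_0$.

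\begin{theorem}\label{main2}\emph{(\textbf{Main Theorem 2})}
Let $(\V,\ga)$ be as in Theorem \ref{main1}, and let $0<\ep<\frac14$.
\begin{itemize}
\item[(i)] There is a set $Y_1\subset\Si$ with $\vol(Y_1\cap B_L)=O(L^{3-1/24})$ such that, for $y\notin Y_1$, the geodesic $\underline c_y(s)$ exists in $\V^+$ and lies on the future boundary of $D^+(B_{r(y)})$ for $0\leq s\leq(1-\ep)r(y)$.
\item[(ii)] There are a compact set $K\subset\Si_0$ and a set $Y_2\subset\Si$ with
$$\limsup_{L\to\infty}\frac{\vol(Y_2\cap B_L)}{\vol(B_L)}\leq\ep$$
such that, for $y\notin Y_1\cup Y_2$, we have $\underline c_y(s)\in J^+(K)$ for $(\frac12+\ep)r(y)\leq s\leq(1-\ep)r(y)$.
\end{itemize}
\end{theorem}

\begin{remark}
By Fubini's theorem there are radii $R_j\to\infty$ for which all but a fraction $2\ep$ of the generators issuing from $\partial B_{R_j}$ have affine length at least $(\frac12-2\ep)R_j$ inside $J^+(K)$. So a singularity that cuts off null infinity in the manner of \cite{Ch1,RS} is incompatible with a global maximal foliation.
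\end{remark}

\begin{remark}
We do not prove global existence. Also, Christodoulou's condition concerns every generator, and we do not know whether the exceptional sets in Theorem \ref{main2} can be removed. In Theorem \ref{main1} an exceptional set is necessary, because some observers fall into black holes.
\end{remark}

The proof has three steps. Let $\psi_t$ be Witten's harmonic spinor on $\Si_t$. It is well known that $m$ controls $\nabla\psi_t$; see \cite{Wi}, and \cite{BF} for quantitative uses of this. We show that $m$ also controls the time derivative, and that the spinor is a barrier for the lapse:
$$\int_\Si|\partial_t\psi_t|^2\leq100\pi m,\qquad |\psi_t|^4\leq N\leq1.$$
Hence up to time $T$ the lapse can collapse only on a volume $O(T^2)$, which is negligible at scale $T$.

Next we use congruences of maximizing geodesics, defined by a Hopf--Lax formula. The Raychaudhuri equation bounds their Jacobians. These are standard tools of Lorentzian comparison geometry \cite{TG,Mc}. Combined with the mass bounds, they show that most geodesics of a congruence nearly conserve their energy.

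Finally we sum the errors over all scales. We find that geodesics from a fixed compact set fill almost the whole Minkowskian volume at arbitrarily late times. This is possible only if almost all of them are complete.

The paper is organized as follows. Section \ref{preliminaries} recalls the Dirac operator and the equations of a maximal foliation. Section \ref{spinor} proves the estimates for the spinor and the lapse. Section \ref{congruence} studies the congruences and proves the main theorems. The Appendix verifies the basic properties of the Hopf--Lax formula.

\section{Preliminaries}\label{preliminaries}

\subsection{The Dirac operator on weighted spaces}

An oriented 3-manifold is parallelizable, hence spin. Fix a spin structure. Let $\mH$ be the Hilbert space of spinor fields $\phi$ with $\nabla\phi\in L^2$ and $r^{-1}\phi\in L^2$. Compactly supported fields are dense in $\mH$.

\begin{lemma}\label{witten}\emph{(\cite{Wi}, \cite{PT}, Section 6 of \cite{Ba2})}
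Let $g$ be a metric on $\Si$ with $g_{ij}-\de_{ij}=O_2(r^{-\tau})$, $\tau>\frac12$, and with $R_g\geq0$ integrable. Let $D$ be its Dirac operator.
\begin{itemize}
\item[(i)] $D:\mH\to L^2$ is an isomorphism, and $\int|D\phi|^2=\int|\nabla\phi|^2+\frac14R_g|\phi|^2$ for $\phi\in\mH$. If moreover $D\phi$ is smooth and compactly supported, then $\phi\in L^2$.
\item[(ii)] Let $\psi^\infty$ be a smooth spinor field which, near infinity in each end, has unit length and constant components in an orthonormal frame $e_i=\partial_i+O_1(r^{-\tau})$. Then $\psi=\psi^\infty-D^{-1}D\psi^\infty$ is smooth, $D\psi=0$, $|\psi|\to1$ at infinity, and
\begin{equation}\label{witten identity}
\int_\Si|\nabla\psi|^2+\tfrac14R_g|\psi|^2=4\pi m.
\end{equation}
\end{itemize}
\end{lemma}

\subsection{Geometry of a maximal foliation}

Since $\tr k=0$, the volume element $dv$ of $g=g_t$ does not depend on $t$. We write $\vol$ for this measure on $\Si$, and $d\Vol=N\,dt\,dv$ for the spacetime volume. Since $\partial_tg=O_1(r^{-\tau-1})$, the time derivative of the integral in (\ref{mass}) is $O(R^{-\tau})$. So $m$ does not depend on $t$ either.

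The constraint equations and the lapse equation are
$$R_g=|k|^2+2G(n,n),\qquad \dv k=G(n,\cdot)|_{T\Si_t},\qquad \triangle N=VN,$$
where $V=|k|^2+Ric_\ga(n,n)$. We have $Ric_\ga(n,n)=\frac12\big(G(n,n)+\sum_iG(e_i,e_i)\big)$, and the dominant energy condition gives $G(e_i,e_i)\leq G(n,n)$. The two energy conditions therefore imply
\begin{equation}\label{energy conditions}
|k|^2\leq V\leq R_g,\qquad|\dv k|\leq\tfrac12R_g.
\end{equation}

Let $c(s)$ be a future causal geodesic. Write $c'=En+p$ with $p$ tangent to $\Si_t$, so that $|p|\leq E$. We call $E$ the \emph{energy}. The acceleration of $n$ is $\nabla N/N$, so $dE/ds=-k(p,p)-E\,p(N)/N$. Hence
\begin{equation}\label{energy ode}
\frac{ds}{dt}=\frac NE,\qquad\Big|\frac{d\log E}{dt}\Big|\leq N|k|+|\nabla N|.
\end{equation}

\section{Spinor evolution}\label{spinor}

Transport orthonormal frames by $\partial_te_i=-Nk_{ij}e_j$. This identifies the spinor bundles of all the metrics $g_t$ isometrically, and it preserves the condition $e_i=\partial_i+O_1(r^{-\tau})$. So we may use the same space $\mH$ and the same $\psi^\infty$ for all $t$. Let $D_t$ and $\psi_t$ be given by Lemma \ref{witten} for $g_t$.

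\subsection{Estimates on one slice}

\begin{lemma}\label{slice}
For every $t\geq0$,
\begin{equation}\label{slice estimates}
|\psi_t|^4\leq N\leq1,\qquad\int_{\Si_t}|\nabla N|^2+N^2|k|^2\leq16\pi m.
\end{equation}
\end{lemma}
\begin{proof}
The lapse is subharmonic and tends to $1$, so $N\leq1$. The Lichnerowicz formula gives $\triangle|\psi|^2\geq\frac12R_g|\psi|^2$, and therefore $\triangle|\psi|^4\geq R_g|\psi|^4\geq V|\psi|^4$. Since $V\geq0$ and $|\psi|^4-N\to0$ at infinity, the maximum principle gives $|\psi|^4\leq N$.

The function $h=N-|\psi|$ is bounded, with $\nabla h$ and $h/r$ in $L^2$. Also $V\in L^1$. So we may test the lapse equation with $h$, and we get
$$\int|\nabla N|^2+VN^2=\int\langle\nabla N,\nabla|\psi|\rangle+VN|\psi|.$$
By the Cauchy--Schwarz inequality the left side is at most $\int|\nabla\psi|^2+V|\psi|^2$. This is at most $16\pi m$ by (\ref{witten identity}) and (\ref{energy conditions}).
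\end{proof}

\subsection{Estimates in time}

\begin{theorem}\label{time derivative}
The map $t\mapsto\psi_t-\psi^\infty$ is $C^1$ into $\mH$, and for every $t$,
$$\|\partial_t\psi_t\|_{L^2(\Si)}\leq10\sqrt{\pi m}.$$
\end{theorem}
\begin{proof}
By Bourguignon and Gauduchon \cite{BG}, a variation $\dot g$ of the metric changes the Dirac operator by
$$\dot D\phi=-\tfrac12\dot g_{ij}\,e_i\cdot\nabla_j\phi+\tfrac14\big(d\tr\dot g-\dv\dot g\big)\cdot\phi.$$
In our case $\dot g=2Nk$ is trace free, so
\begin{equation}\label{Ddot}
\dot D\phi=-Nk_{ij}\,e_i\cdot\nabla_j\phi-\tfrac12\big(k(\nabla N,\cdot)+N\dv k\big)\cdot\phi.
\end{equation}
The coefficients are smooth in $(t,x)$. Locally uniformly in $t$, those of first order are $O(r^{-\tau-1})$ and those of order zero are $O(r^{-\tau-2})$. Hence $D_t:\mH\to L^2$ is $C^1$ in operator norm, and $D_t\psi^\infty$ is $C^1$ in $L^2$. This proves the first claim. The field $\xi=\partial_t\psi_t\in\mH$ satisfies $D\xi=-\dot D\psi$.

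Diagonalizing $k$ shows that $|k_{ij}e_i\cdot\nabla_j\psi|\leq|k||\nabla\psi|$. By (\ref{energy conditions}), and since $N,|\psi|\leq1$, we can take a factor $R_g^{1/2}$ out of every term in (\ref{Ddot}):
$$|\dot D\psi|\leq R_g^{1/2}H,\qquad H=|\nabla\psi|+\tfrac12|\nabla N|+\tfrac14R_g^{1/2}|\psi|.$$
By (\ref{witten identity}) and (\ref{slice estimates}), $\|H\|_{L^2}\leq(2+2+1)\sqrt{\pi m}$.

Now we argue by duality. Let $\beta$ be a smooth compactly supported spinor field, and put $\phi=D^{-1}\beta$. By Lemma \ref{witten}(i), $\phi\in L^2$ and $\|R_g^{1/2}\phi\|_{L^2}\leq2\|\beta\|_{L^2}$. Approximating $\xi$ in $\mH$ by compactly supported fields justifies an integration by parts, and we obtain
$$\Big|\int\langle\xi,\beta\rangle\Big|=\Big|\int\langle D\xi,\phi\rangle\Big|\leq\int H\,R_g^{1/2}|\phi|\leq10\sqrt{\pi m}\,\|\beta\|_{L^2}.$$
Since $\beta$ is arbitrary, the estimate follows.
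\end{proof}

\begin{proposition}\label{lapse}
There is $w_0\in L^6(\Si)$, and for each $T>0$ there is a function $b_T$ with $\|b_T\|_{L^2(\Si)}\leq10\sqrt{\pi m}\,T$, such that almost everywhere on $\Si$,
\begin{equation}\label{lapse bound}
\max_{0\leq t\leq T}\big(1-N(t,\cdot)\big)\leq4w_0+4b_T.
\end{equation}
In particular, for every $\de\in(0,1)$,
\begin{equation}\label{collapse}
\vol\Big\{\min_{0\leq t\leq T}N(t,\cdot)\leq1-\de\Big\}\leq6400\pi m\,T^2\de^{-2}+(8\|w_0\|_{L^6})^6\de^{-6}.
\end{equation}
\end{proposition}
\begin{proof}
Put $w_0=1-|\psi_0|$, which lies in $L^6$ by the Sobolev inequality on $(\Si,g_0)$. Put $b_T=\int_0^T|\partial_t\psi_t|\,dt$. Since $dv$ is independent of $t$, the bound for $b_T$ follows from Theorem \ref{time derivative}. For each $t\leq T$ we have almost everywhere
$$1-N\leq1-|\psi_t|^4\leq4(1-|\psi_t|)\leq4w_0+4b_T.$$
Take $t$ rational and use the continuity of $N$ to get (\ref{lapse bound}). Chebyshev's inequality gives (\ref{collapse}).
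\end{proof}

\section{Congruence method}\label{congruence}

In this section $C$ denotes a constant that depends on the initial data and on parameters declared fixed, but never on the scales $L,T,R,\la$. To a large scale $L$ we always associate
\begin{equation}\label{scales}
\de=L^{-1/24},\qquad\ell=\de L.
\end{equation}
Then $\de=\ell^{-1/23}$ and $\ell^{-\tau}\leq\de$. Points of $\V^+$ are written $q=(t,z)$, and $r(q)=r(z)$.

\subsection{Almost conservation of energy}

Let $f$ be a locally Lipschitz function on $\Si$. Let $\mu=1$ (the timelike case) or $\mu=0$ (the null case). The \emph{value function} of $f$ is
\begin{equation}\label{value}
S(q)=\max\{f(y)+\mu\,d(y,q):\ y\in J^-(q)\cap\Si_0\},\qquad q\in\V^+.
\end{equation}
For $U\subset\Si$, let $\Om_U$ be the set of points $q$ with $t>0$ which have a maximizer in $U$.

Suppose that $U$ is open, $f$ is smooth on $U$, and $E_0=\sqrt{\mu+|\nabla f|^2}$ is positive on $U$. For $y\in U$ let $c_y$ be the geodesic with initial velocity $E_0n-\nabla f$. We say that $c_y$ is \emph{active} at $s\geq0$ if $c_y(s)$ is defined, lies in $\V^+$, and satisfies $S(c_y(s))=f(y)+\mu s$. By the reverse triangle inequality, the active parameters form an interval starting at $0$. Denote its endpoint by $s_*(y)\in[0,\infty]$. Write the pullback of $d\Vol$ under $(y,s)\mapsto c_y(s)$ as $E_0W\,ds\,dv$. The following facts are proved in the Appendix.

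\begin{lemma}\label{HJ}
\begin{itemize}
\item[(i)] $S$ is locally Lipschitz, and $S(q')\geq S(q)+\mu\,d(q,q')$ for $q'\in J^+(q)$.
\item[(ii)] If $y\in U$ is a maximizer for $q$, then $q=c_y(s)$ for an active $s$. If $S$ is differentiable at $q\in\Om_U$, then the pair $(y,s)$ is unique and $\partial_tS=NE$ at $q$. So functions of $(y,s)$ are defined almost everywhere on $\Om_U$, and for $F\geq0$,
\begin{equation}\label{area formula}
\int_{\Om_U}F\,d\Vol=\int_U\int_0^{s_*(y)}F\,E_0W\,ds\,dv(y).
\end{equation}
\item[(iii)] On $[0,s_*)$ the function $W$ is positive and $W^{1/(2+\mu)}$ is concave. Also $W(0)=1$, and $W'(0)$ equals
\begin{equation}\label{theta}
\theta_0=\big(g^{ij}-E_0^{-2}\nabla^if\nabla^jf\big)\big(E_0k_{ij}-\nabla_i\nabla_jf\big).
\end{equation}
\end{itemize}
\end{lemma}

Suppose that $\mu=1$ and $\theta_0\leq3/b$ for some $b>0$. Extending $W^{1/3}$ by $1+s/b$ on $[-b,0]$ gives a concave function that vanishes at $-b$. Therefore
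\begin{equation}\label{bishop}
W(s)/(b+s)^3\ \text{ is nonincreasing on the active interval.}
\end{equation}
Note also that $s\leq t$ when $\mu=1$, because $N\leq1\leq E$.

At scale $L$, we measure the deviation of $c_y$ from free motion by the nondecreasing function
$$\si(t)=\int_0^t\frac{E_0}{E}\,\mathbf 1_{\{E\geq E_0/2\}}\Big(N|k|+|\nabla N|+\frac{1-N}{L}\Big)dt',$$
where the integral is taken along $c_y$. By (\ref{energy ode}),
\begin{equation}\label{sigma bound}
\Big|1-\frac{E_0}{\max(E,E_0/2)}\Big|\leq\si.
\end{equation}
An active point with $t\leq L$ is called \emph{good} if $\si\leq\de$ there, and \emph{bad} otherwise. Up to a good point, (\ref{sigma bound}) gives $|1-E_0/E|\leq\de$. Since $E_0s-t=\int_0^t(NE_0/E-1)\,dt'$, good points satisfy
\begin{equation}\label{good}
|E-E_0|\leq2\de E_0,\qquad|E_0s-t|\leq2\ell.
\end{equation}

\begin{lemma}\label{energy lemma}
Fix $\La\geq1$, and let $L$ be large. Suppose that $\vol(U)\leq\La L^3$ and $\La^{-1}\leq E_0\leq\La$ on $U$. Suppose also that, on active segments with $t\leq L$, we have $s\leq\La L$ and
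\begin{equation}\label{spreading}
W(s_2)\leq\La\de^{-3}W(s_1)\quad\text{for }s_1\leq s_2.
\end{equation}
Let $M(y)$ be the supremum of $\si W$ on such a segment. Then
\begin{equation}\label{bad}
\int_UM\,dv\leq C\de^6L^3,\qquad\Vol\{\text{bad points of }\Om_U\}\leq C\de^5L^4.
\end{equation}
Moreover there is $Z\subset\Si$ with $\vol(Z)\leq C\de L^3$ such that the following hold on each segment $[0,L]\times\{z\}$ with $z\notin Z$:
\begin{itemize}
\item[(a)] $N\geq1-\de$, and $S$ is differentiable at $(t,z)$ for almost every $t$;
\item[(b)] $\int_0^L(E-E_0)_+\mathbf 1_{\Om_U}\,dt\leq\ell$;
\item[(c)] the times at which $(t,z)$ is a bad point of $\Om_U$ have measure at most $\ell$.
\end{itemize}
\end{lemma}
\begin{proof}
Parametrize the geodesics by $t$. By (\ref{energy ode}) and (\ref{area formula}), the measure $W\,dt\,dv(y)$ on active segments corresponds to $(E/E_0)\,dt\,dv(z)$ on $\Om_U$. Let $\mathcal G=\Om_U\cap\{t\leq L,\ E\geq E_0/2\}$. Since $W\leq\La\de^{-3}$, its $dt\,dv$ measure satisfies $|\mathcal G|\leq C\de^{-3}L^4$. By (\ref{spreading}), $M\leq\La\de^{-3}\int W\frac{d\si}{dt}\,dt$. Therefore
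\begin{align*}
\int_UM\,dv&\leq C\de^{-3}\int_{\mathcal G}\Big(N|k|+|\nabla N|+\frac{1-N}L\Big)dt\,dv\\
&\leq C\de^{-3}\big(L^{1/2}|\mathcal G|^{1/2}+L^{-5/6}|\mathcal G|^{5/6}\big)\leq C\de^{-6}L^{5/2}=C\de^6L^3.
\end{align*}
The second line uses H\"older's inequality on $[0,L]\times\Si$, together with (\ref{slice estimates}) and (\ref{lapse bound}).

At a bad point $W\leq M/\de$. Since $s\leq\La L$, formula (\ref{area formula}) gives the second bound in (\ref{bad}). By (\ref{sigma bound}) we have $(E-E_0)_+\leq\si E$, so
$$\int_{\Om_U\cap\{t\leq L\}}(E-E_0)_+\,dt\,dv\leq\La L\int_UM\,dv\leq C\de^6L^4.$$
Now (a) holds outside a set of volume $C\de L^3$, by (\ref{collapse}) and Rademacher's theorem. Properties (b) and (c) follow from Chebyshev's inequality.
\end{proof}

\subsection{Filling the light cone}

For $v\in(0,1)$ put
$$\Ga=(1-v^2)^{-1/2},\qquad a=\Ga v,\qquad\kappa=\tfrac12(1-\Ga^{-1}),\qquad\mC_T=\{r<vt,\ t\leq T\}.$$
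Let $S_v$ be the value function of $-ar$ with $\mu=1$. We first estimate it at one scale.

\begin{lemma}\label{one scale}
Fix $v$. For large $L$ there is $Z\subset\Si$ with $\vol(Z)\leq C\de L^3$ such that, for $z\notin Z$ and $t\leq L$, we have $N\geq1-\de$ and
\begin{align}
S_v(t,z)&\leq\Ga t-\min\{ar,(\Ga+1)L\}+C\ell,\label{upper}\\
S_v(t,z)&\geq t/\Ga+\kappa(t-r/v)-C\ell\qquad\text{if }t\geq r/v.\label{lower}
\end{align}
\end{lemma}
\begin{proof}
Choose a smooth function $\chi$ with $0\leq\chi'\leq1$, $\chi=\frac32$ on $[0,1]$, and $\chi(\rho)=\rho$ for $\rho\geq2$. Let $S$ be the value function of $f=-a\ell\chi(r/\ell)$. Then $f\leq-ar$ and $|S-S_v|\leq C\ell$, so it suffices to estimate $S$.

We have $E_0\leq\Ga+C\de$ everywhere, and $|E_0-\Ga|\leq C\de$ where $r\geq2\ell$. By (\ref{theta}), $\theta_0=\tr k=0$ on $B_\ell$, and $\theta_0\leq C/\ell$ elsewhere. So (\ref{bishop}) gives (\ref{spreading}), and Lemma \ref{energy lemma} applies to $U=\{ar<(\Ga+3)L\}$. Take $Z$ from that lemma and fix $z\notin Z$.

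Since $d(y,q)\leq t$, every point with $0<t\leq L$ and $S>-(\Ga+1)L$ lies in $\Om_U$. At such points $\partial_tS=NE\leq\Ga+C\de+(E-E_0)_+$. Integrating the derivative of $\max\{S,-(\Ga+1)L\}$ and using (b), we get (\ref{upper}).

Now let $r=r(z)\leq vL$. Then $S\geq f(z)>-(\Ga+1)L$ on the whole segment over $z$, so this segment lies in $\Om_U$ for $t>0$. Put $u(t)=S(t,z)-t/\Ga$. Then $u(0)\geq-ar-C\ell$ and $u'\geq1-\de-\Ga^{-1}\geq\kappa$. At a good point with maximizer $y$, (\ref{good}) gives
$$u=f(y)+s-t/\Ga\geq f(y)-C\ell.$$
So there is a constant $C_1$ such that $r(y)>2\ell$ at every good point with $u<-C_1\ell$. At these points
$$u'=NE-\Ga^{-1}\geq\Ga-\Ga^{-1}-C\de=av-C\de.$$
If $u(r/v)<-C_1\ell$, then $u<-C_1\ell$ on all of $[0,r/v]$, and (c) gives
$$u(r/v)\geq u(0)+(av-C\de)(r/v-\ell)\geq-C\ell.$$
Thus $u(r/v)\geq-C\ell$ in every case. Together with $u'\geq\kappa$, this proves (\ref{lower}).
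\end{proof}

The next result treats all scales at once. It says that most of the cone is reached by geodesics from a fixed compact set.

\begin{proposition}\label{filling}
Fix $v$ and $\La$, and let $R$ be large. Let $K\supset B_R$ be compact. Let $f$ be a smooth function with $|f+ar|\leq\La R$ on $\Si$, and suppose that
$$\big||\nabla f|-a\big|\leq\La r^{-\tau},\qquad|\nabla^2f|\leq\La r^{-1}\qquad\text{on }\Si\setminus K.$$
Then, with $\mu=1$,
$$\limsup_{T\to\infty}T^{-4}\Vol(\mC_T\cap\Om_{\Si\setminus K})\leq CR^{-1/23},$$
where $C$ does not depend on $R$, $K$ or $f$.
\end{proposition}
\begin{proof}
Put $u=S-t/\Ga$. Consider a scale $L$ with $\ell\geq R$. Then $|S-S_v|\leq\La\ell$, so (\ref{upper}) and (\ref{lower}) hold for $S$, with the set $Z$ of Lemma \ref{one scale}. On $\{r>\ell\}\setminus K$ we have $|E_0-\Ga|\leq C\de$ and $\theta_0\leq C/\ell$. Hence Lemma \ref{energy lemma} applies to any open $U\subset\{\ell<r<CL\}\setminus K$. By (\ref{good}),
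\begin{equation}\label{u good}
|u-f(y)|\leq C\ell\quad\text{at good points of }\Om_U.
\end{equation}

\emph{Step 1: one shell.} Let $U=\{\ell<r<3\ell\}\setminus K$. We claim that
\begin{equation}\label{shell}
\Vol(\Om_U\cap\{t\leq T\})\leq C\de T^4\quad\text{for all }T\geq L.
\end{equation}
By (\ref{u good}), $|u|\leq C\ell$ at good points. Over $z\notin Z$, the function $u$ increases at rate at least $\kappa$, by Lemma \ref{HJ}(i). So the good points over $z$ lie in a time interval of length $C\ell$. If $ar(z)\geq(\Ga+1)L$ there are none, because (\ref{upper}) gives $u\leq-L+C\ell$. Adding $[0,L]\times Z$ and the bad points, we obtain (\ref{shell}) for $T=L$.

Next consider the geodesics from $U$ that are still active at time $L$, and let $s_1$ be their parameter at that time. By (\ref{bishop}), and since $s\leq t$, the volume they sweep out between the times $L$ and $T$ is at most
\begin{equation}\label{later}
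CT^4\int\frac{W(s_1)}{(\ell+s_1)^3}\,dv.
\end{equation}
Suppose the point at time $L$ is good. Then $s_1\geq L/(2\Ga)$, and concavity gives $W\geq W(s_1)/8$ on $[s_1/2,s_1]$. The case $T=L$ then shows that $\int W(s_1)\,dv\leq C\de L^3$ over these geodesics. So they contribute at most $C\de T^4$ to (\ref{later}). Suppose instead that the point is bad. Then $W(s_1)\leq M/\de$, and by (\ref{bad}) these geodesics contribute at most $CT^4\de^5L^3\ell^{-3}=C\de^2T^4$. This proves (\ref{shell}).

\emph{Step 2: all shells.} Sum (\ref{shell}) over the scales with $\ell=2^jR\leq T^{23/24}$, $j\geq0$. Since $\de=\ell^{-1/23}$, the points with $t\leq T$ which have a maximizer in $\{r\leq T^{23/24}\}\setminus K$ have volume at most $CR^{-1/23}T^4$.

For the remaining maximizers take $L=T$. A maximizer $y$ of $(t,z)\in\mC_T$ satisfies $f(y)+T\geq f(z)$, so $r(y)<CT$. Let $U=\{\ell<r<CT\}\setminus K$. By (\ref{u good}), $u\leq C\ell$ at good points of $\Om_U$. If such a point lies in $\mC_T$ and $z\notin Z$, then (\ref{lower}) gives $0\leq t-r/v\leq C\ell$. Adding $[0,T]\times Z$ and the bad points, we get $\Vol(\mC_T\cap\Om_U)\leq C\de T^4=o(T^4)$.
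\end{proof}

Taking $K=B_R$ and $f=-\frac12aR\chi(2r/R)$, we obtain in particular
\begin{equation}\label{future fills}
\limsup_{T\to\infty}T^{-4}\Vol\big(\mC_T\setminus J^+(B_R)\big)\leq CR^{-1/23}.
\end{equation}

\subsection{Proof of the main Theorems}

\noindent\textbf{Proof of Theorem \ref{main1}.}
Fix $0<v_0<v_1<v<1$ with $v_0(1-v_0^2)^{-1/2}>2P$. Let $0<\eta<(v-v_1)/2$. The constants $C$ below do not depend on $\eta$. Put
$$\omega_v=\int_{\{w\in\R^3:\,|w|<v\}}(1-|w|^2)^{-2}\,dw.$$

\emph{Step 1: an expanding congruence.} Choose a smooth function $h$ on $[0,\infty)$ with $h(\rho)=\sqrt{1-\rho^2}$ on $[0,v-\eta]$, $h'=-a$ on $[v,\infty)$, and $|h'|+|h''|\leq C$. This is possible because $-a$ is the derivative of $\sqrt{1-\rho^2}$ at $v$. For large $\la$ and for $o\in\R^3$ with $|o|\leq v_1\la$, let
$$F(x)=\la\,h(|x-o|/\la).$$
In Minkowski space, the geodesics defined by $F$ on $\{|x-o|\leq(v-\eta)\la\}$ are the straight lines through the event $(-\la,o)$.

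We flatten $F$ near $\Si_{int}$ with a logarithmic cutoff. Let $\zeta$ be smooth, with $\zeta=0$ on $(-\infty,\frac14]$ and $\zeta=1$ on $[\frac12,\infty)$. Set $f=F(0)$ on $\Si_{int}$, and on every end set
$$f=F(0)+\zeta\Big(\frac{\log r}{\log\la}\Big)\big(F-F(0)\big).$$
Define
$$K=\Si_{int}\cup\{|x-o|\leq v\la\},\qquad K'=\{r\geq\la^{1/2},\ |x-o|\leq(v-\eta)\la\}.$$
Proposition \ref{filling} applies with $R=(v-v_1)\la$, and with $\La$ independent of $\la$, $o$ and $\eta$.

Let $\Theta=E_0(\theta_0^+/3)^3$, where $\theta_0^+=\max(\theta_0,0)$. We evaluate (\ref{theta}) on four parts of $K$.
\begin{itemize}
\item Where $r\leq\la^{1/4}$, we have $\theta_0=\tr k=0$.
\item Where $\la^{1/4}\leq r\leq\la^{1/2}$, we have $E_0\leq C$ and $|\theta_0|\leq C/(r\log\la)$. The integral of $\Theta$ over this part is at most $C(\log\la)^{-2}$.
\item On $K'$, we have $E_0=\la/F+O(r^{-\tau})$ and $\theta_0=3/F+O(r^{-1-\tau})$. Here $1/F$ is bounded in $L^3(K')$, and $r^{-1-\tau}\to0$ in $L^3(K')$.
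\item Where $(v-\eta)\la\leq|x-o|\leq v\la$, we have $\Theta\leq C\la^{-3}$.
\end{itemize}
Consequently, as $\la\to\infty$ and uniformly in $o$,
\begin{equation}\label{Theta}
\int_{K'}|\Theta-\la F^{-4}|\,dv=o(1),\qquad\int_K\Theta\,dv\leq l\,\omega_v+C\eta+o(1).
\end{equation}
For the second bound we substituted $x=o+\la w$ in the integral of $\la F^{-4}$.

\emph{Step 2: counting volume.} Keep $\la$ and $o$ fixed and let $T\to\infty$. The set
$$\mathcal P_T=\{r<vt,\ t^2-r^2<T^2\}$$
is contained in $\mC_{\Ga T}$. By Proposition \ref{lapse} and asymptotic flatness of $g_0$, its volume is $(\frac14l\,\omega_v+o(1))T^4$, as in $l$ copies of Minkowski space.

We need an upper bound for proper time in $\mathcal P_T$. Let $v'\in(0,1)$, with associated constants $\Ga'$ and $a'$. For $y\in K\cap J^-(q)$ we have $d(y,q)\leq S_{v'}(q)+a'\max_Kr$. Apply (\ref{upper}) to $v'$ with $L=\Ga T$. Outside a subset of $\mathcal P_T$ of volume $o(T^4)$, it gives
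$$\max_{y\in K}d(y,q)\leq\Ga'(t-v'r)+o(T).$$
The infimum of $\Ga'(t-v'r)$ over $v'$ is $\sqrt{t^2-r^2}$. Since $r/t$ ranges over the compact interval $[0,v]$, finitely many $v'$ achieve this infimum up to a factor $1+\eta$. Hence $\max_Kd(\cdot,q)\leq(1+2\eta)T$ on $\mathcal P_T$, outside a set of volume $o(T^4)$.

Concavity gives $W\leq(1+\theta_0^+s/3)^3$. Combining this with Proposition \ref{filling} and (\ref{area formula}), we get
\begin{align*}
\frac{l\,\omega_v}4-C\la^{-1/23}&\leq\lim_{T\to\infty}T^{-4}\int_K\int_0^{\min\{s_*,(1+2\eta)T\}}E_0\Big(1+\frac{\theta_0^+s}3\Big)^3ds\,dv\\
&=\frac{(1+2\eta)^4}4\int_{K\cap\{s_*=\infty\}}\Theta\,dv.
\end{align*}
The equality is dominated convergence, since a geodesic with $s_*<\infty$ contributes nothing in the limit. Comparing with (\ref{Theta}), we see that the integral of $\Theta$ over $K\cap\{s_*<\infty\}$ is at most $C\eta+o(1)$ as $\la\to\infty$. On $K'$ we have $\la F^{-4}\geq\la^{-3}$. A geodesic with $s_*=\infty$ is future complete. Therefore, uniformly in $o$,
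\begin{equation}\label{incomplete}
\vol\{y\in K':\ c_y\text{ is future incomplete}\}\leq(C\eta+o(1))\la^3.
\end{equation}

\emph{Step 3: varying the center.} Given a large ball $B_R$ as in the theorem, take $\la=R/(v_1-v_0)$. Let $\la^{1/2}\leq r(y)\leq R$ and $|p|\leq P$. Write the covector dual to $p$ as $(1-|w|^2)^{-1/2}w_i\,dx^i$. For large $R$ we have $|w|\leq v_0$. Put $o=x(y)-\la w$. Then $|o|\leq v_1\la$, and for this center $o$ we have $y\in K'$ and $-\nabla f(y)=p$. So the geodesic determined by $(y,p)$ is $c_y$.

For fixed $y$, the map $p\mapsto o$ is injective and $dp\leq C\la^{-3}do$. Integrating (\ref{incomplete}) over $|o|\leq v_1\la$, we find that these pairs $(y,p)$ give incomplete geodesics on a set of measure at most $(C\eta+o(1))R^3$. The pairs with $r(y)<\la^{1/2}$ have measure $o(R^3)$. Since $\eta$ is arbitrary, the theorem follows. \hfill$\Box$

\bigskip
\noindent\textbf{Proof of Theorem \ref{main2}.}
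We regard $\ep$ as fixed. Take $\mu=0$ and $f=r$, so that $c_y=\underline c_y$. If $c_y$ is active at $q$, then $J^-(q)\cap\Si_0$ is contained in $B_{r(y)}$ and contains the boundary point $y$. So $q$ lies on the future boundary of $D^+(B_{r(y)})$.

Let $U=\{\ell<r<L\}$, so that $\Om_U=\{t>0,\ \ell<S<L\}$. On $U$ we have $E_0=1+O(\de)$. By (\ref{theta}), $\theta_0=-2/s_0$ with $s_0=(1+O(\de))r$. By concavity, $W$ is nonincreasing, $s_*\leq s_0$, and
$$W\leq(1-s/s_0)^2.$$
So Lemma \ref{energy lemma} applies. Let $z\notin Z$ with $r(z)>\ell$. Integrating $\partial_tS=NE$ and using (b), we get
$$\min\{S(t,z),L\}\leq r(z)+t+C\ell\qquad\text{for }t\leq L.$$
Hence $\Om=\Om_U\cap\{t\leq L\}$ contains $Q=\{r+t<L\}$, up to a set of volume $C\de L^4$.

By (a), $\Vol(Q)=\frac13l\pi L^4+O(\de L^4)$. The comparison Jacobian has the same total:
$$\int_U\int_0^{s_0}E_0(1-s/s_0)^2\,ds\,dv=\int_U\tfrac13E_0s_0\,dv=\tfrac13l\pi L^4+O(\de L^4).$$
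Let $s_L(y)\leq s_*(y)$ be the supremum of the active parameters with $t\leq L$. Applying (\ref{area formula}) to $\Om$, we conclude that
\begin{gather}
\int_U\int_0^{s_0}\Big((1-s/s_0)^2-W\mathbf 1_{\{s<s_L\}}\Big)ds\,dv\leq C\de L^4,\label{defect}\\
\Vol(\Om\setminus Q)\leq C\de L^4.\label{outside}
\end{gather}
The integrand in (\ref{defect}) is nonnegative.

(i) Let $Y_1$ be the union of $\Si_{int}$ and the set where $s_*\leq(1-\ep)r$. For $y\in Y_1$ with $L/2<r<L$, the inner integral in (\ref{defect}) is at least $L/C$. So these points have volume at most $C\de L^3$. Summing over dyadic shells proves (i).

(ii) Let $K=B_R$, and let $Y_2$ be the set of $y\notin Y_1$ with $c_y((\frac12+\ep)r)\notin J^+(K)$. Points outside $Y_1\cup Y_2$ have the required property. It remains to choose $R$ so that $Y_2$ is small.

Let $y\in Y_2$ lie in the shell $U'=\{(1-\frac\ep4)L<r<L\}$, and let
$$s\in I(y)=\big[(\tfrac12+\tfrac\ep2)r(y),\,(\tfrac12+\ep)r(y)\big],\qquad s<s_L.$$
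Then $q=c_y(s)$ does not lie in $J^+(K)$. If $q$ is good, (\ref{good}) gives $t\geq(\frac12+\frac\ep4)L$ for large $L$. If also $q\in Q$, then $r(q)<L-t\leq vt$ with $v=\frac{2-\ep}{2+\ep}$, so $q\in\mC_L$. By (\ref{area formula}), (\ref{bad}) and (\ref{outside}),
$$\int_{Y_2\cap U'}\int_{I(y)}E_0W\mathbf 1_{\{s<s_L\}}\,ds\,dv\leq\Vol\big(\mC_L\setminus J^+(K)\big)+C\de L^4.$$
By (\ref{defect}), the left side is at least $C^{-1}L\vol(Y_2\cap U')-C\de L^4$. Then (\ref{future fills}) gives
$$\vol(Y_2\cap U')\leq\big(CR^{-1/23}+o(1)\big)L^3\qquad\text{as }L\to\infty.$$
Summing over a geometric sequence of shells, we see that $Y_2$ has upper density at most $CR^{-1/23}$. This is at most $\ep$ when $R$ is large. \hfill$\Box$

\section{Appendix}

We prove Lemma \ref{HJ}. We use the following standard facts \cite{ON}. The set $J^-(q)\cap\V^+$ is compact, and the same holds with $q$ replaced by a compact set. The distance $d$ is continuous, and causally related points are joined by a maximizing geodesic. In particular the maximum in (\ref{value}) exists.

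\subsection{The value function}

The inequality in (i) is the reverse triangle inequality. For the Lipschitz property, choose a smooth global $g_t$-orthonormal frame $e_i$. The causal curves ending at $(t,z)$ are the solutions of $\dot z=Nw^ie_i$ with that endpoint, where $w$ is a measurable function of time with $|w|\leq1$. So $S(t,z)$ is the supremum over $w$ of
$$f(z(0))+\mu\int_0^tN\sqrt{1-|w|^2}\,dt'.$$
By Gronwall's inequality this expression is locally Lipschitz in the endpoint, uniformly in $w$. This proves (i).

Let $y\in U$ be a maximizer for a point $q$ with $t>0$, and let $X$ be the initial velocity of a maximizing geodesic from $y$ to $q$.

Suppose $\mu=1$. If $X$ were null, moving $y$ a distance $\varepsilon$ along the spatial part of $X$ would increase $d(y,q)$ by at least a multiple of $\sqrt\varepsilon$, while $f$ would change by $O(\varepsilon)$. So $X$ is timelike, and we take it to be a unit vector. The first variation formula gives $df(Y)+\ga(X,Y)=0$ for $Y\in T_y\Si$. Thus $X=E_0n-\nabla f$.

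Suppose $\mu=0$. Since $df(y)\neq0$, the point $y$ is not in the open set $I^-(q)$, so $X$ is null. Moving $y$ in any direction $Y$ with $\ga(X,Y)>0$ enters $I^-(q)$, and therefore $df(Y)\leq0$. So the spatial part of $X$ is a positive multiple of $-\nabla f$. In both cases $q=c_y(s)$ with $s$ active.

Write $\Phi(y,s)=c_y(s)$ and $X=\partial_s\Phi$. Since $\ga(X,X)=-\mu$ is constant, $\ga(X,\partial_{y^i}\Phi)$ does not depend on $s$. Hence
\begin{equation}\label{gauss}
\ga(X,d\Phi)=-d(f+\mu s).
\end{equation}
Now let $S$ be differentiable at an active point $\Phi(y,s)$ with $s>0$. The function $S\circ\Phi-f-\mu s$ is nonnegative and vanishes at $(y,s)$. So $d(S\circ\Phi)=d(f+\mu s)$ there. By (i), $dS(Y)\geq\mu\sqrt{-\ga(Y,Y)}$ for all future causal $Y$, and equality holds at $Y=X$. This forces $dS$ to be a multiple of $\ga(X,\cdot)$. Since $d(f+\mu s)\neq0$, (\ref{gauss}) shows that $dS=-\ga(X,\cdot)$.

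Therefore $\partial_tS=NE$, and $dS$ determines the geodesic, hence the pair $(y,s)$. Formula (\ref{area formula}) now follows from Rademacher's theorem, the area formula, and the positivity of $W$ proved below. This gives (ii).

\subsection{The Jacobian}

At $s=0$ the normal component of $X$ is $E_0$, so $W(0)=1$. While $W>0$, the map $\Phi$ is a local diffeomorphism. By (\ref{gauss}), $X$ is then locally a geodesic gradient field, and its divergence is $\theta=W'/W$. The Raychaudhuri equation and the strong energy condition give $\theta'\leq-\theta^2/(2+\mu)$. This is the concavity of $W^{1/(2+\mu)}$.

The spacetime covariant derivative $\bar\nabla X$ is symmetric and annihilates $X$. On $\Si_0$ we have $\ga^{-1}=g^{-1}-n\otimes n$ and $n=(X+\nabla f)/E_0$. Also $\ga(\bar\nabla_iX,\partial_j)=E_0k_{ij}-\nabla_i\nabla_jf$. Taking the trace gives (\ref{theta}).

It remains to show that $W$ has no zero before $s_*$. For $\mu=0$, a zero is a focal point of the level surface of $f$ through $y$. Beyond it, $c_y$ lies in the chronological future of that surface, and hence of points where $f>f(y)$. So $c_y$ is no longer active. For $\mu=1$, a zero is a focal point of the hypersurface $\Phi(\cdot,\varepsilon)$, taken near $y$ with $\varepsilon$ small and reparametrized so that $f+s$ is constant on it. This hypersurface is orthogonal to $X$ by (\ref{gauss}). By (i), an active geodesic maximizes the distance from it, so it has no focal point in its interior. This proves (iii).

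\end{document}
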